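\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Nondegeneracy along a Path and Global Controllability\\ of the No-Slip Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that a viscous incompressible fluid in a smooth bounded domain of dimension two or three, with the no-slip boundary condition, can be brought from any state exactly to rest, or arbitrarily close to any other state, in any positive time, by a force supported in an arbitrarily small ball. This solves the global controllability problem of J.-L.~Lions. The force can be taken in an explicit space of dimension at most $10$ in the plane and at most $18$ in space, independent of the viscosity. The proof uses two indices, each the infimum over a parameter of a time integral along a path. Quantitative nondegeneracy of one index lets us enlarge the control region with almost no disturbance at the wall. That of the other gives exact control by finitely many actuators.

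\section{Introduction}

This article concerns the control of a fluid governed by
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=\eta,\qquad \dv u=0,\qquad
u|_{\partial\Omega}=0,\qquad u(0)=u_0,
\end{equation}
on $(0,T)\times\Omega$, where $\Omega$ is a bounded domain in $\R^d$ and $d=2$ or $3$. The force $\eta$ is at our disposal, but it must vanish outside a given open set $D\subset\Omega$. The problem of J.-L.~Lions (1991) asks whether every initial state can be driven close to any prescribed state, and exactly to rest, at any prescribed time $T$. The state may be large, and both $T$ and $D$ may be small.

Small data are well understood; see Imanuvilov (2001) and Fern\'andez-Cara et al.\ (2004). For large data, we refer to Coron and Fursikov (1996) and Fursikov and Imanuvilov (1999) when there is no boundary, and to Coron (1996) and Coron, Marbach and Sueur (2020) under Navier slip conditions. These works flush the domain with a fast potential flow. At a no-slip wall such a flow creates a strong Prandtl layer. The closest global results for that case, by Guerrero, Imanuvilov and Puel (2012) in a cube and by Coron, Marbach, Sueur and Zhang (2019) in a rectangle, need an additional small force distributed over the domain. We know of no earlier solution of the problem without such a force.

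A second line of research restricts $\eta(t)$ to a finite-dimensional space. Agrachev and Sarychev (2005), Shirikyan (2006) and Nersesyan (2021) proved approximate controllability on the torus by a few Fourier modes. Agrachev (2014) asked for a finite-dimensional control space that is also localized and independent of $\nu$. See Nersesyan and Rissel (2025) for progress on the two-dimensional torus, and Liu and Xiang (2026) for related weak observability estimates. These results concern approximate control or finite-dimensional projections. Exact control meets a further obstacle: in dimension two or more, M\"untz's theorem prevents null controllability of the heat equation by finitely many fixed actuators (Avdonin and Ivanov (1995)). Linearization at rest is therefore not a promising approach.

Our starting point is an idea from the statistics of diffusions. Uchida and Yoshida (2012) bound from below an index of the form
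\[
\inf_\theta\int_0^T|f(X_t,\theta)|^2\,dt
\]
although $f$ has zeros. A finite Taylor jet of $f(\cdot,\theta)$ is nondegenerate, so $f(\cdot,\theta)$ cannot be small at all of finitely many sample positions, which do not depend on $\theta$. The path $X$ visits every one of these positions, and a modulus of continuity turns one good value into a bound on the integral. We apply this scheme with $\theta$ the terminal value of an adjoint equation and $f$ its smoothed vorticity. The path is the position of a fixed sensor relative to a fluid that we shake. The parameter is now infinite-dimensional, so the order of the jet must tend to infinity, and we track all constants in that order.

The first aim of this article is to solve Lions' problem. This needs a further ingredient. Instead of flushing the domain, we enlarge the control region in small steps. Each step uses a harmonic flow of frequency $\ell$ that carries a layer of thickness about $h$ into the region already controlled. The flow has size $e^{-c\ell}$ at the wall. Its deformation, and the reciprocal of an occupation index, are only $e^{Ch\ell}$. For small $h$, the smallness at the wall outweighs every loss. The second aim is to achieve exact control with finitely many actuators, by the scheme described above.

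Several other ideas are borrowed. The enlargement of the set of available forces follows Agrachev and Sarychev (2005), in a form close to Glatt-Holtz, Herzog and Mattingly (2018). Linearization about a loop is Coron's return method; compare Coron and Lissy (2014) and Nersesyan (2021). The use of potential flows to carry fluid goes back to Coron (1996); see also Glass and Horsin (2010). Kelvin transforms of harmonic exponentials appear in Dos Santos Ferreira et al.\ (2009), and oscillating sensors in Castro and Zuazua (2005). The harmonic extension of sums of eigenfunctions and the iteration over shrinking time intervals follow Lebeau and Robbiano (1995).

\section{Controllability of the no-slip fluid and the main theorems}

We work under the following condition.
\begin{description}
\item[{[A]}] $d\in\{2,3\}$ and $\nu>0$. The set $\Omega\subset\R^d$ is open, bounded and connected, with $C^\infty$ boundary. The set $D\subset\Omega$ is open and nonempty.
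\end{description}
We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing. Let $H$ be the space of solenoidal $L^2$ fields tangent to $\partial\Omega$, and $P$ the orthogonal projection onto $H$. Put $V=H\cap H_0^1$, $H_4=H\cap L^4$, and $A=-P\Delta$ with $D(A)=V\cap H^2$. A \emph{strong solution} is one in $C([0,T];V)\cap L^2(0,T;D(A))$. We regard the curl as the matrix $(\curl v)_{ij}=\partial_jv_i-\partial_iv_j$, so that
\begin{equation}\label{id}
z\cdot\nabla v+v\cdot\nabla z=(\curl v)z+(\curl z)v+\nabla(z\cdot v).
\end{equation}

Let $B_r$ be the ball of radius $r$ about the origin. After a translation and a parabolic rescaling, we may assume $\overline{B_7}\subset D$. Let $\rho_0(x)=\exp(-1/(1-4|x|^2))$ on $B_{1/2}$ and $\rho_0=0$ elsewhere, and set
\[
\rho(x)=(\rho_0*\rho_0)(x)\,(1+|x|^2)^{-(d+1)/2}.
\]
The first factor is radially nonincreasing, is positive exactly on $B_1$, and has a nonnegative Fourier transform. The second is strictly radially decreasing, and its Fourier transform is a positive multiple of $e^{-|\xi|}$. Hence
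\begin{equation}\label{rho}
\nabla\rho(x)=-k(|x|)x\ \text{ with $k>0$ on $(0,1)$},\qquad
\hat\rho(|\xi|):=\int\rho(x)e^{-i\xi\cdot x}dx\ge ce^{-|\xi|}.
\end{equation}
Let $e_1,\dots,e_d$ be the standard basis, and put $w_{ij}=(\partial_j\rho)e_i-(\partial_i\rho)e_j$ for $i<j$. Choose solenoidal fields $z_j\in C_c^\infty(B_7)$ with $z_j=e_j$ on $B_6$. For instance, take $z_j=\partial_i(x_i\vartheta)e_j-\partial_j(x_i\vartheta)e_i$ with $i\ne j$ and a cutoff $\vartheta$. Write $z[y]=\sum_jy_jz_j$ for $y\in\R^d$. The control space is
\[
E=\operatorname{span}\{\rho e_j,\ w_{ij},\ z_j,\ \Delta z_j,\ z_i\cdot\nabla z_j+z_j\cdot\nabla z_i\}\subset C_c^\infty(D;\R^d),
\]
where $i=j$ is allowed in the last family. Thus $\dim E\le d(d+3)$, and $E$ depends only on the ball chosen in $D$.

\begin{theorem}\label{T1}
Assume $[A]$. For every $T>0$ and $u_0\in V$, there is $\eta\in L^2(0,T;E)$ such that \eqref{NS} has a strong solution on $[0,T]$ with $u(T)=0$.
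\end{theorem}

\begin{theorem}\label{T2}
Assume $[A]$. For every $T>0$, $\delta>0$ and $u_0,u_1\in V$, there is $\eta\in L^2(0,T;E)$ such that \eqref{NS} has a strong solution on $[0,T]$ with $\|u(T)-u_1\|_{H^1}<\delta$.
\end{theorem}

Section \ref{S3} states two auxiliary theorems, which identify the quantities to be estimated. The estimates are made in Section \ref{S4}. Theorems \ref{T1} and \ref{T2} are deduced in Section \ref{S5}, and the auxiliary theorems are proved in Section \ref{S6}. Data in $H$, boundary controls and other targets are discussed in Section \ref{S7}.

\section{Fast transport and a criterion for exact control}\label{S3}

We use the following classical facts; see Fujita and Morimoto (1970), Giga (1985), Giga and Miyakawa (1985) and Galdi (2011).
\begin{description}
\item[{[S1]}] $P$ is bounded on $L^p$ for $1<p<\infty$ and on $H^k$. The embedding $H\cap H^1\subset D(A^{1/8})$ is continuous. For $1<p\le p'<\infty$ and bounded $t>0$,
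\[
\|e^{-tA}Pg\|_{p'}+t^{1/2}\|\nabla e^{-tA}Pg\|_{p'}\le Ct^{-\frac d2(\frac1p-\frac1{p'})}\|g\|_p .
\]
\item[{[S2]}] For $u_0\in H_4$ and $\eta\in L^2(0,T;L^2)$, we read \eqref{NS} as
\[
u(t)=y(t)-\int_0^te^{-\nu(t-s)A}P\dv(u\otimes u)\,ds,\qquad
y(t)=e^{-\nu tA}u_0+\int_0^te^{-\nu(t-s)A}P\eta\,ds .
\]
The map $(u_0,\eta)\mapsto y$ is continuous into $C([0,T];H_4)$, and $\|e^{-tA}P\dv F\|_4\le Ct^{-7/8}\|F\|$. Bounded $H_4$-valued solutions exist locally and are unique. The bounded functions $y:[0,T]\to H_4$ for which a solution exists on $[0,T]$ form an open set in the supremum norm, and $u$ depends continuously on $y$. If $u_0\in V$, the solution is strong. If $\eta=0$ and $t>0$, then $u(t)\in D(A)$, and $u_0\mapsto u(t)$ is continuous from $H_4$ to $V$ where defined.
\item[{[S3]}] On a smooth bounded connected domain, the divergence has a right inverse (Bogovskii's operator) that maps $C_c^\infty$ functions of mean zero to $C_c^\infty$ fields and is bounded from $H_0^k$ to $H_0^{k+1}$.
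\end{description}

The first auxiliary theorem says that fast stirring away from the wall acts as a linear inviscid transport, with only polynomial losses. Fix once and for all $b\in C_c^\infty((0,1);[-1,1])$ that equals $1$ on some interval and takes the value $-1$.

Fix a compact set $\cK\subset\Omega$. For each large $K$, let a smooth vector field $X$, a smooth matrix field $Z$ and a smooth family of vector fields $f(s)$, $0\le s\le1$, be given, all supported in $\cK$. The field $X$ need not be solenoidal. Let $\Phi_s$ be its flow, put $\Phi_s^*\alpha=(D\Phi_s)^{\mathsf T}\alpha\circ\Phi_s$, and define
\[
\cT\alpha=(\curl\alpha)X+\nabla(X\cdot\alpha)+ZP\alpha,\qquad U(s)=e^{-s\cT}.
\]
If $Z=0$, then $\cT$ is the Lie derivative of one-forms and $U(s)=\Phi_{-s}^*$. In general, $U$ is a bounded perturbation of this group on $H_0^1$ and on $H^2\cap H_0^1$.
\begin{description}
\item[{[H1]}] For some $\gamma\ge1$ and all large $K$, the norms $\|X\|_{C^3}$, $\sup_{|s|\le1}\|\Phi_s\|_{C^3}$ and $\sup_s\|f(s)\|_{C^2}$ are at most $K^\gamma$.
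\item[{[H2]}] Either $Z=0$, or $X$ and $Z$ stay bounded in every $C^k$ as $K\to\infty$.
\end{description}

\begin{theorem}\label{T3}
Assume $[A]$, $[H1]$ and $[H2]$. There is an integer $q$, depending only on $\gamma$, with the following property. Put $\ep=K^{-q}$ and $a(t)=\ep^{-1}b'(t/\ep)$. Let $r:L^2(0,\ep;H^1)\to L^2(0,\ep;L^2)$ be an affine map whose value at $0$ and whose linear part have norm at most $\ep$. Then, for each $u_0\in D(A)$ and all large $K$, the problem
\begin{equation}\label{fast}
\partial_tv+\nu Av+P\big(v\cdot\nabla v+a(\curl v)X+aZv\big)=P\big(\ep^{-1}f(t/\ep)+r(v)\big),\qquad v(0)=u_0,
\end{equation}
has a strong solution on $[0,\ep]$, and
\[
\Big\|v(\ep)-u_0-P\int_0^1U(-b(s))f(s)\,ds\Big\|_4\longrightarrow0\qquad(K\to\infty).
\]
\end{theorem}

We turn to exact control. Let $n$ be a large integer and $\tau=n^{-2}$. For a path $\xi\in C_c^\infty((0,\tau);\R^d)$, put $\bar u(t)=z[\xi'(t)]$. This field solves \eqref{NS} with the force
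\begin{equation}\label{loop}
\bar\eta=\partial_t\bar u-\nu\Delta\bar u+\bar u\cdot\nabla\bar u,
\end{equation}
which takes values in $E$. The adjoint of the linearization at $\bar u$ is
\begin{equation}\label{adj}
-\partial_t\varphi+\nu A\varphi+P\big(-\bar u\cdot\nabla\varphi+(D\bar u)^{\mathsf T}\varphi\big)=0,\qquad \varphi(2\tau)=\theta\in H.
\end{equation}
With the convention $\inf\emptyset=\infty$, define the key index
\[
\chi_n=\inf\Big\{\int_0^{2\tau}\sum_{i<j}\langle\varphi(t),w_{ij}\rangle^2dt\ :\ \|\theta\|=1,\ \|\varphi(0)\|\ge e^{-n^{16}}\Big\}.
\]
\begin{description}
\item[{[H3]}] There is $C$ such that, for every large $n$, some path with $\|\xi\|_{C^2}\le1/n$ has $\chi_n\ge e^{-Cn^{16}}$.
\end{description}

\begin{theorem}\label{T4}
Assume $[A]$ and $[H3]$. For each $T>0$ there is $\delta>0$ such that the conclusion of Theorem \ref{T1} holds whenever $u_0\in V$ and $\|u_0\|_{H^1}\le\delta$.
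\end{theorem}

\begin{example}
The motion of the path is essential. Let $\Omega$ be a disc centered at the origin and $\xi=0$. A Stokes eigenfunction whose vorticity has nonzero angular frequency is orthogonal to $w_{12}$. Taking it as $\theta$ gives $\chi_n=0$ for all large $n$.
\end{example}

\section{Nondegeneracy of the key indices}\label{S4}

\subsection{Preliminary estimates}

Let $(\phi_k)$ be an orthonormal basis of $H$ with $A\phi_k=\mu_k\phi_k$. The matrices $\curl\phi_k$ are orthogonal in $L^2$, have squared norm $2\mu_k$, and satisfy $(\Delta+\mu_k)\curl\phi_k=0$. By the mean value property of the Helmholtz equation, $\rho*\curl\phi_k=\hat\rho(\sqrt{\mu_k})\curl\phi_k$ on $B_5$. For $\varphi=\sum a_k\phi_k$, set
\begin{equation}\label{ext}
F_\varphi(y,x)=\sum_ka_k\,\hat\rho(\sqrt{\mu_k})\cosh(y\sqrt{\mu_k})\curl\phi_k(x),\qquad(y,x)\in\R\times\Omega.
\end{equation}
On a slab where the series converges in $L^2$, this function is harmonic and even in $y$. Moreover, $F_\varphi(0,\cdot)=\rho*\curl\varphi$ on $B_5$.

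The first lemma gives a nondegenerate jet. It is related to the spectral inequality of Chaves-Silva and Lebeau (2016), which has the sharp exponent $1/2$ but observes the velocity instead of its curl.

\begin{lemma}\label{jet}
There is $C$ such that, for every large $\Lambda$, some integer $J\le C\Lambda^{3/4}$ satisfies
\[
\max_{|\mathbf j|\le J}|\partial^{\mathbf j}(\rho*\curl\varphi)(0)|\ge e^{-C\Lambda^{3/4}}\|\varphi\|
\qquad\text{for all }\varphi\in\operatorname{span}\{\phi_k:\mu_k\le\Lambda\}.
\]
\end{lemma}

\begin{proof}
Let $\varphi\ne0$. By \eqref{rho}, $\|F_\varphi(0,\cdot)\|\ge ce^{-\sqrt\Lambda}\|\varphi\|$. Put $F=F_\varphi/\|F_\varphi(0,\cdot)\|$. Then $\|F(y,\cdot)\|\le e^{|y|\sqrt\Lambda}$, and $H^2$ regularity for $A$ gives $\|F(0,\cdot)\|_{H^1}\le C\sqrt\Lambda$. The trace inequality on surfaces parallel to $\partial\Omega$ yields
\[
\int_{\dist(x,\partial\Omega)<\delta}|F(0,x)|^2dx\le C\delta\,\|F(0,\cdot)\|\,\|F(0,\cdot)\|_{H^1}\le\tfrac12
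\]
for $\delta=c\Lambda^{-1/2}$ with $c$ small. Define
\[
N(r)=\min\big(1,\ \max\{|F(y,x)|:|y|\le r,\ \dist(x,\partial\Omega)\ge r\}\big).
\]
We have shown that $N(\delta)\ge c$.

Fix a small $R_0$ such that $\Omega$ has interior tangent balls of radius $2R_0$. We claim that, for $0<2r\le R\le R_0$,
\begin{equation}\label{three}
\log\frac1{N(R)}\le C\frac Rr\Big(\log\frac1{N(r)}+R\sqrt\Lambda+\log\frac1r\Big).
\end{equation}
Let $(y_1,x_1)$ attain the maximum in $N(r)$. If $\dist(x_1,\partial\Omega)\ge R$, then $N(R)\ge N(r)$ and the claim holds. Otherwise, let $x_2$ be the point at distance $2R$ from $\partial\Omega$ on the inward normal through $x_1$. Let $m(t)$ be the $L^2$ norm of $F$ on the ball of radius $t$ about $(y_1,x_2)$. The mean value inequality gives $N(r)\le Cr^{-2}m(2R-r/2)$. Also $m(R/2)\le CN(R)$ unless $N(R)=1$, and $m(2R)\le Ce^{3R\sqrt\Lambda}$. Expansion in spherical harmonics shows that $\log m$ is convex in $\log t$. Thus
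\[
m(2R-r/2)\le m(R/2)^\lambda\,m(2R)^{1-\lambda}\qquad\text{with }\lambda\ge cr/R,
\]
and \eqref{three} follows.

Taking $(r,R)=(\delta,\delta^{1/2})$ gives $\log(1/N(\delta^{1/2}))\le C\delta^{-1}$. Taking next $(r,R)=(\delta^{1/2},R_0)$ gives $\log(1/N(R_0))\le C\delta^{-3/2}\le C\Lambda^{3/4}$. Since $\Omega$ is connected, the three-ball inequality along a chain of boundedly many balls of fixed size now gives, for any fixed small $r_0$,
\[
\sup_{|(y,x)|\le r_0}|F|\ge e^{-C\Lambda^{3/4}}.
\]
By the Cauchy estimates for harmonic functions, we can fix $r_0$ so that the Taylor remainder of $F$ after degree $J$ is at most $e^{C\sqrt\Lambda-J}$ on this ball. Let $J$ be the integer part of a large multiple of $\Lambda^{3/4}$. Then some derivative of $F$ at the origin, of order at most $J$, has size at least $e^{-C\Lambda^{3/4}}$. Since $F$ is even in $y$ and $\partial_y^2F=-\Delta_xF$, this derivative is a signed sum of at most $d^J$ derivatives in $x$ of the same order. The lemma follows.
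\end{proof}

The second lemma supplies one path that detects all jets. Markov's inequality takes the place of the determinant estimate in Lemma 1 of Uchida and Yoshida (2012). Put
\[
\tau=n^{-2},\qquad t_*=n^{-50},\qquad L=n^{20}.
\]

\begin{lemma}\label{path}
For large $n$, there is $\xi\in C_c^\infty((0,t_*);\R^d)$ with $\|\xi\|_{C^2}\le1/n$ and the following property. Let $W$ be continuous on $[0,2\tau]\times B_3$, with $|W|\le1$ and $\partial_tW+\nu\Delta W=0$. Put $\omega=\max_{0\le t\le t_*}|W(t,-\xi(t))|$. Then
\[
|\partial_x^{\mathbf j}W(t_*,0)|\le2e^{2n|\mathbf j|}(\omega+e^{-L})\quad(|\mathbf j|<L),\qquad
\int_0^{t_*}|W(t,-\xi(t))|^2dt\ge\tfrac18t_*\omega^3 .
\]
\end{lemma}

\begin{proof}
Divide $(0,t_*)$ into $L^3$ equal intervals. In each of them, let $-\xi$ start from $0$, visit every point of the grid of mesh $e^{-n}L^{-3}$ in $[0,e^{-n}]^d$, and return to $0$. It moves along segments, in equal times, with a fixed smooth profile that is constant near its endpoints. The number of segments is polynomial in $n$, so $\|\xi\|_{C^2}\le n^Ce^{-n}\le1/n$.

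The interior gradient estimate, iterated on $k$ nested cylinders, bounds the space derivatives of $W$ of order $k\ge1$ by $(Ck/\sqrt\tau)^k$ on $[0,\tau]\times B_1$. By the equation, the space-time derivatives of order $L$ are at most $(CL^2/\tau)^L=(Cn^{42})^L$ there. Let $p$ be the Taylor polynomial of $W$ of degree $L-1$ at $(t_*,0)$. On the box $Q=[0,t_*]\times[0,e^{-n}]^d$ we obtain
\[
|W-p|\le(Cn^{42}t_*)^L\le e^{-L}.
\]
Rescale $Q$ to the unit cube. By Markov's inequality, each partial derivative increases the supremum norm of a polynomial of degree less than $L$ by a factor of at most $2L^2$. Every point of the cube is within $L^{-3}$, in each coordinate, of the rescaled graph of $-\xi$. Hence $\sup_Q|p|\le2(\omega+e^{-L})$. Applying Markov's inequality $|\mathbf j|$ more times gives the first assertion, because $2L^2e^n\le e^{2n}$.

The function $t\mapsto W(t,-\xi(t))$ is $Cn^2$-Lipschitz on $[0,t_*]$. Its modulus is therefore at least $\omega/2$ on an interval of length $\omega t_*/2$. This gives the second assertion.
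\end{proof}

\subsection{Nondegeneracy of the index $\chi_n$}

\begin{proposition}\label{P1}
Under $[A]$, Condition $[H3]$ is satisfied.
\end{proposition}

\begin{proof}
Take $\xi$ from Lemma \ref{path}. Let $\varphi$ solve \eqref{adj} with $\|\theta\|=1$ and $\|\varphi(0)\|\ge e^{-n^{16}}$. The energy estimate gives $\|\varphi(t)\|\le C$ and $\|\varphi(t_*)\|\ge ce^{-n^{16}}$. On $B_6$ we have $\bar u=\xi'(t)$, so $(\partial_t+\xi'\cdot\nabla+\nu\Delta)\curl\varphi=0$ there. Consequently
\[
W(t,x)=(\rho*\curl\varphi(t))(x+\xi(t))
\]
is bounded by a constant and solves $\partial_tW+\nu\Delta W=0$ for $x\in B_3$. Integration by parts gives $W_{ij}(t,-\xi(t))=-\langle\varphi(t),w_{ij}\rangle$.

Split $\varphi(t_*)=e^{-\nu(2\tau-t_*)A}\theta$ into the parts $\varphi^-$ and $\varphi^+$ with eigenvalues at most, and greater than, $\Lambda=n^{20}$. Then $\|\varphi^+\|\le e^{-\nu n^{18}}$, so $\|\varphi^-\|\ge ce^{-n^{16}}$. By Lemma \ref{jet}, some derivative of $\rho*\curl\varphi^-$ at $0$, of order at most $J\le Cn^{15}$, has size at least $e^{-Cn^{16}}$. On the other hand, \eqref{ext} gives, for $|y|\le1$,
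\[
\|F_{\varphi^+}(y,\cdot)\|\le C\sup_{\mu>\Lambda}\sqrt\mu\,e^{\sqrt\mu-\nu\tau\mu}\le e^{-\nu n^{18}/2}.
\]
The same derivative of $\rho*\curl\varphi^+$ is thus at most $(CJ)^Je^{-\nu n^{18}/2}$, which is negligible. Since $\xi(t_*)=0$, we conclude that
\[
\max_{|\mathbf j|\le J}|\partial_x^{\mathbf j}W(t_*,0)|\ge e^{-Cn^{16}}.
\]
Apply Lemma \ref{path} to a fixed multiple of a suitable entry of $W$. As $nJ\le Cn^{16}$ and $L=n^{20}$, its first assertion gives $\omega\ge e^{-Cn^{16}}$. Its second assertion then gives $\chi_n\ge e^{-Cn^{16}}$.
\end{proof}

\subsection{Nondegeneracy of the occupation index}

Let $O\subset\Omega$ be open. Let $B$ be a ball with $\overline B\subset\Omega$, and suppose that $x_0\in\partial B$ and $\overline B\setminus\{x_0\}\subset O$. We construct a flow that carries every point near $x_0$ into $O$.

\begin{proposition}\label{P2}
There are positive constants $\gamma_0,c_0,h_0$ and a compact set $\cK_0\subset\Omega$ with the following property. For each $h\in(0,h_0)$, there are a compact set $\Gamma\subset O$, a function $\kappa\in C_c^\infty(O;[0,1])$ equal to $1$ near $\Gamma$, and an open neighborhood $\cU\subset\Omega$ of $x_0$. For all large $\ell$, with $K=e^{h\ell}$, there are fields $X,y,z\in C_c^\infty(\Omega)$ such that $\supp X\subset\cK_0$, $z=Py$, and:
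\begin{description}
\item[(i)] The flow $\Phi_s$ of $X$ satisfies $\|X\|_{C^3}+\sup_{|s|\le1}\|\Phi_s\|_{C^3}\le K^{\gamma_0}$.
\item[(ii)] On $\Omega\setminus\Gamma$, $\ |y|+|\Delta z|+|\curl z|+|(\curl z)z|+|z-X|\le e^{-c_0\ell}$.
\item[(iii)] The occupation time $I(x)=\int_0^1\kappa(\Phi_{b(s)}(x))\,ds$ satisfies $\inf_{x\in\cU}I(x)\ge K^{-\gamma_0}$.
\end{description}
\end{proposition}

It is essential that $\gamma_0$ and $c_0$ do not depend on $h$. Note also that Gronwall's lemma with $\|DX\|_\infty$ would give only $\exp(K^C)$ in (i).

\begin{proof}
In this proof, $c$ and $C$ are independent of $h$ and $\ell$, and $\ell$ is large depending on $h$.

\emph{Construction.} Choose Euclidean coordinates in which $0$ and $x_0=Re_1$ are antipodal points of $\partial B$. Then $0\in O$. Put
\[
\sigma=\frac{Rx_1}{|x|^2}-1,\qquad \zeta=\frac{Rx_2}{|x|^2},\qquad
M=|x|^{2-d}e^{\ell(\sigma+h)},\qquad \psi=M\sin(\ell\zeta).
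\]
We have $B=\{\sigma>0\}$, and $\sigma<0$ outside $\overline B$. The function $\psi$ is the Kelvin transform of a harmonic exponential, so it is harmonic away from $0$. The vectors $\nabla\sigma$ and $\nabla\zeta$ are orthogonal and have length $R/|x|^2$. Hence, on any fixed compact subset of $\overline\Omega\setminus\{0\}$,
\begin{equation}\label{psi}
c\ell M\le|\nabla\psi|\le C\ell M,\qquad |D^k\psi|\le C_k\ell^kM,\qquad|\nabla M|\le C\ell M .
\end{equation}

Fix a small closed ball $\Gamma_0\subset O$ about $0$, and a closed collar $\Gamma_1$ of $\partial\Omega$ in $\overline\Omega$ disjoint from $\overline B\cup\Gamma_0$. Choose $c_0>0$ with $\sigma\le-4c_0$ on $\Gamma_1$, and put $h_0=\min(c_0/4,1/10)$. Then $M\le Ce^{-3c_0\ell}$ on $\Gamma_1$. Fix $\vartheta\in C_c^\infty(\Omega\setminus\{0\};[0,1])$ equal to $1$ near the closure of $\Omega\setminus(\Gamma_0\cup\Gamma_1)$, and let $\cK_0=\supp\vartheta$. Fix a smooth $g\ge0$ with $g(t)=0$ for $t\le1$ and $g(t)=t+2$ for $t\ge2$. For integer $\ell$, define
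\[
m=\vartheta e^{-hg(\sigma/h)},\qquad X=m^\ell\nabla\psi,\qquad
\Gamma=\Gamma_0\cup\{\sigma\ge h\},\qquad \cU=\{x\in\Omega\setminus\{0\}:\sigma>-h\}.
\]
The set $\{\sigma\ge h\}\cup\{0\}$ is a closed ball in $\overline B\setminus\{x_0\}$, so $\Gamma$ is a compact subset of $O$. Choose any $\kappa$ as in the statement. Note that $0\le m\le1$, that $|\nabla m|\le C$, and that
\begin{equation}\label{amp}
me^{\sigma+h}\le e^{3h}\ \text{ everywhere},\qquad me^{\sigma+h}\le e^{-h}\ \text{ where }\sigma\ge2h .
\end{equation}

\emph{Proof of (ii).} The function $\Delta(\vartheta\psi)$ has one part supported in the interior of $\Gamma_0$ and one supported in $\Gamma_1$. The integral of the first is the flux of $\nabla\psi$ through $\partial\Gamma_0$, which vanishes because $\psi$ is odd in $x_2$. So the second also has integral zero. By [S3], the two parts equal $-\dv y_0$ and $-\dv y_1$, where $y_0$ is smooth and supported in $\Gamma_0$, $y_1\in C_c^\infty(\Omega)$, and $\|y_1\|_{C^2}\le e^{-2c_0\ell}$. Put
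\[
y=y_0+y_1,\qquad z=\nabla(\vartheta\psi)+y.
\]
Then $z$ is solenoidal and compactly supported, and $z=Py$. Outside $\Gamma$ we have $y=y_1$, $\curl z=\curl y_1$, $\Delta z=\dv\curl y_1$ and $|z|\le K^3$. There, too, $z-X-y_1=\nabla(\vartheta\psi)-\vartheta^\ell\nabla\psi$, which vanishes off $\Gamma_1$ and is $O(\ell e^{-3c_0\ell})$ on $\Gamma_1$. This proves (ii).

\emph{Proof of (i).} By \eqref{psi} and \eqref{amp}, $\|X\|_{C^3}\le K^4$. More precisely,
\[
|DX|\le C\ell^2m^{\ell-1}M,\qquad X\cdot\nabla\psi\ge c\ell^2m^\ell M^2\ge0 .
\]
Let $S=\{me^{\sigma+h}\ge e^{-h/2}\}$. Outside $S$ we have $|DX|\le1$. On $S$, \eqref{amp} gives $-3h/2\le\sigma\le2h$, so $m\ge1/2$ and $cK^{-1/2}\le M\le CK^3$. Since $|\psi|\le M$, it follows that
\[
|DX|\le C\,\frac{X\cdot\nabla\psi}{M}\le C\,\frac{X\cdot\nabla\psi}{|\psi|+K^{-1}}\qquad\text{on }S.
\]
The function $\psi$ is nondecreasing along each trajectory. Using it as the variable of integration, we get
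\[
\int_{-1}^1|DX|(\Phi_s(x))\,ds\le2+C\int_{|t|\le CK^3}\frac{dt}{|t|+K^{-1}}\le C\log K.
\]
The propagator of the variational equation is therefore at most $K^C$ between any two times in $[-1,1]$. The second and third derivatives of $\Phi_s$ solve the same equation, with sources polynomial in lower derivatives of $\Phi_s$ and in derivatives of $X$. Variation of constants gives (i).

\emph{Proof of (iii).} Let $x\in\cU$. We claim that $\Phi_s(x)\in\Gamma$ for some $|s|\le1$. Suppose not. We may assume $\psi(x)\ge0$, since otherwise we reverse time and change the sign of $\psi$. Outside $\Gamma\cup\Gamma_1$ we have $X=\nabla\psi$, and \eqref{psi} gives $|X\cdot\nabla M|\le C_1|\nabla\psi|^2$. Thus, until the trajectory meets $\Gamma_1$, the function $Y(s)=(M+2C_1\psi)(\Phi_s(x))$ satisfies
\[
Y'\ge C_1|\nabla\psi|^2\ge c\ell^2Y^2,\qquad Y(0)\ge M(x)\ge c,\qquad Y\le CM .
\]
In particular $M\ge c$ along the forward trajectory, so it cannot meet $\Gamma_1$. Then $Y$ blows up before time $C\ell^{-2}<1$. This is impossible, because $M$ is bounded outside $\Gamma_0$, and the claim follows.

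Finally, $b$ is Lipschitz and takes every value in $[-1,1]$, while $|X|\le K^4$ and $\kappa=1$ near $\Gamma$. One visit to $\Gamma$ therefore gives $I(x)\ge K^{-5}$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S5}

For $u,u'\in H_4$ and $t\ge0$, write $u\rightsquigarrow_tu'$ if, for every $\delta>0$, some $E$-valued $L^2$ control of duration less than $t+\delta$ takes $u$ to within $\delta$ of $u'$ in $L^4$. This relation is closed in $u'$. By [S2], a control chosen for one initial state also works for nearby states. Hence $u\rightsquigarrow_tu'$ and $u'\rightsquigarrow_{t'}u''$ imply $u\rightsquigarrow_{t+t'}u''$. Put
\[
\cC=\{g\in H_4:u\rightsquigarrow_0u+g\text{ for all }u\in H_4\},\qquad \cG=\{g:\R g\subset\cC\}.
\]
Then $\cC$ is closed and stable under addition, and $\cG$ is a closed subspace of $H_4$. To prove $g\in\cC$ it is enough to treat $u\in D(A)$, since a short free evolution leads to a nearby state in $D(A)$. We shall show that $\cG=H_4$.

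\medskip\noindent\emph{Step 1. Forces with values in $\cG$ are available.}
Let $\eta\in L^2(0,t;L^2)$, with $P\eta(s)$ in the $L^2$ closure of $\cG$ for almost every $s$. If the corresponding solution exists on $[0,t]$, we claim that $u(0)\rightsquigarrow_tu(t)$.

By [S2], we may assume that $\eta$ is a step function with values in $\cG$. Take a partition $(t_j)$ of $[0,t]$, and replace the Duhamel integral of $\eta$ at time $s$ by
\[
\sum_{t_j\le s}(t_j-t_{j-1})e^{-\nu(s-t_j)A}\eta(t_j).
\]
These sums converge uniformly in $H_4$ as the mesh tends to zero. By [S2], so do the corresponding solutions. Each such solution consists of free evolutions of total duration $t$ and finitely many jumps by elements of $\cG$. Transitivity proves the claim.

\medskip\noindent\emph{Step 2. Three elementary moves.}
First, Theorem \ref{T3} with $X=0$, $Z=0$, $r=0$ and constant $f\in E$ gives $PE\subset\cG$.

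Second, let $|y|\le4$ and $z=z[y]$. Let $\lambda(s)$ be a smooth function supported where $b=1$, and put $f(s)=\lambda(s)w_{ij}$. By \eqref{id}, $u=az+v$ solves \eqref{NS} with the $E$-valued force
\[
a'z-\nu a\Delta z+a^2z\cdot\nabla z+\ep^{-1}f(t/\ep)
\]
if $v$ solves \eqref{fast} with $X=z$, $Z=\curl z$ and $r=0$. Note that $u=v$ at times $0$ and $\ep$. On solenoidal fields compactly supported in $B_6$ we have $\cT=y\cdot\nabla$. Hence $U(-1)w_{ij}=w_{ij}(\cdot+y)$. Since $\int\lambda$ is arbitrary, Theorem \ref{T3} gives
\begin{equation}\label{transl}
w_{ij}^y:=w_{ij}(\cdot-y)\in\cG\qquad(|y|\le4).
\end{equation}

Third, let $g\in\cG\cap C_c^\infty(\Omega)$ and $z=\ep^{1/2}g$. The force $a'z$ is available by Step 1. With this force, $u=az+v$ solves \eqref{NS} if $v$ solves \eqref{fast} with $X=z$, $Z=\curl z$, $r=0$ and
\[
f(s)=\nu\ep^{1/2}b'(s)\Delta g-b'(s)^2\,g\cdot\nabla g .
\]
Here [H1] holds with $\gamma=1$, and $U(s)$ tends strongly to the identity, uniformly for $|s|\le1$. Applying Theorem \ref{T3} to multiples of $g$, we obtain
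\begin{equation}\label{quad}
-tP(g\cdot\nabla g)\in\cC\qquad(t\ge0).
\end{equation}

\medskip\noindent\emph{Step 3. We have $PC_c^\infty(B_2)\subset\cG$.}
The field
\[
\sum_{i<j}w_{ij}\cdot\nabla w_{ij}=\dv\big(|\nabla\rho|^2\,\mathrm{Id}-\nabla\rho\otimes\nabla\rho\big)
\]
is radial, hence a gradient. Therefore $\sum_{i<j}P(w_{ij}^y\cdot\nabla w_{ij}^y)=0$. By \eqref{transl} and \eqref{quad}, every term of this sum belongs to $\cG$. Now \eqref{quad} with $g=w_{ij}^y\pm w_{ij}^{y'}$ gives
\[
P\dv\big(w_{ij}^y\otimes w_{ij}^{y'}+w_{ij}^{y'}\otimes w_{ij}^y\big)\in\cG\qquad(|y|,|y'|\le4).
\]
Let $\varphi\in PL^{4/3}$, the dual of $H_4$, annihilate $\cG$. Let $\Sigma$ be its symmetric gradient, mollified at a scale less than $1$. Then
\[
\int\Sigma:\big(w_{ij}^{x+te}\otimes w_{ij}^{x-te}\big)=0
\]
for $x\in B_2$, $0<t<1$ and unit vectors $e$. Put $e'=(e\cdot e_j)e_i-(e\cdot e_i)e_j$. As $t\uparrow1$, the tensor in this integral is supported in a lens shrinking to $x$. By \eqref{rho}, it equals a positive scalar weight times $-e'\otimes e'+o(1)$ inside the lens. Dividing by the mass of the weight gives $e'\cdot\Sigma(x)e'=0$. Thus the quadratic form of $\Sigma(x)$ vanishes on every coordinate plane, and $\Sigma(x)=0$.

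Removing the mollifier, we find that $\varphi$ is an infinitesimal rigid motion on $B_2$. It is orthogonal to every $\rho e_j$ and $w_{ij}$, so it vanishes on $B_2$. The Hahn--Banach theorem gives the assertion.

\medskip\noindent\emph{Step 4. The control region extends to $\Omega$.}
By partitions of unity, there is a largest open set $O\subset\Omega$ with $PC_c^\infty(O)\subset\cG$. It is nonempty by Step 3. Suppose $O\ne\Omega$. Since $\Omega$ is connected, some point of $O$ is closer to $\Omega\setminus O$ than to $\partial\Omega$. The largest ball in $O$ about this point touches $\Omega\setminus O$ at a point $x_0$. A smaller ball $B$, internally tangent at $x_0$, satisfies the hypotheses of Proposition \ref{P2}.

Take the objects of that proposition, with $h$ to be chosen. For $g\in C_c^\infty(\cU;\R^d)$, put
\[
f(s)=\kappa\,\Phi_{-b(s)}^*(g/I).
\]
With $Z=0$, we have
\begin{equation}\label{hit}
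\int_0^1U(-b(s))f(s)\,ds=\frac gI\int_0^1\kappa\circ\Phi_{b(s)}\,ds=g .
\end{equation}
By (i) and (iii), Condition [H1] holds on $\cK=\cK_0\cup\supp\kappa$, with an exponent $\gamma$ depending only on $\gamma_0$. Indeed, constants that depend on $g$, $\kappa$ or $h$ are absorbed by one further factor $K$. So the integer $q$ of Theorem \ref{T3} is independent of $h$ and $g$. Now fix $h$ with $3qh<c_0$.

Define
\[
\mathcal R(v)=a'y-\nu a\Delta z+a^2(\curl z)z+a(\curl z)v+a(\curl v)(z-X),\qquad r(v)=-(1-\kappa)\mathcal R(v).
\]
By (ii), the constant and linear parts of $r$ have norm at most $C\ep^{-2}e^{-c_0\ell}$. Since $\ep=e^{-qh\ell}$, this is at most $\ep$ for large $\ell$. Let $v$ be the solution given by Theorem \ref{T3}. By \eqref{id} and $z=Py$, the field $u=az+v$ is a strong solution of \eqref{NS} with force
\[
\eta=\kappa\mathcal R(v)+\ep^{-1}f(t/\ep)\in L^2(0,\ep;L^2).
\]
This force is supported in $O$, so Step 1 gives $u_0\rightsquigarrow_\ep u(\ep)$. By \eqref{hit}, $u(\ep)=v(\ep)\to u_0+Pg$ in $L^4$ as $\ell\to\infty$. Hence $PC_c^\infty(\cU)\subset\cG$, which contradicts $x_0\notin O$.

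Thus $O=\Omega$. Compactly supported smooth solenoidal fields are dense in $H_4$, so $\cG=H_4$.

\medskip\noindent\emph{Step 5. Conclusion.}
Let $u_0,u_1\in V$. The free solution starting from $u_1$ is close to $u_1$ in $V$ at a small time $t>0$. By [S2], the same holds for every starting point sufficiently close to $u_1$ in $L^4$. Since $u_0\rightsquigarrow_0u_1$, we can therefore reach any $V$-neighborhood of $u_1$ from $u_0$ in arbitrarily short time, along a strong solution.

Taking $u_1=0$, and then applying Theorem \ref{T4} and Proposition \ref{P1}, we reach $0$ by time $T$. The fluid then stays at rest with $\eta=0$. This proves Theorem \ref{T1}. For Theorem \ref{T2}, choose a control of duration $t'<T/2$ that leads from $0$ to within $\delta$ of $u_1$. Bring $u_0$ to rest by time $T/2$, and start this control at time $T-t'$. \qed

\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{S6}

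We prepare two lemmas for Theorem \ref{T3}. Time norms are taken over $(0,\ep)$, where $\ep\le1$; for example, $L^2H^2=L^2(0,\ep;H^2)$. The symbol $\lesssim$ hides constants independent of $K$ and $\ep$. In $K^C$, the exponent depends only on $\gamma$, and other constants are absorbed by a factor $K$. We use $|a|\lesssim\ep^{-1}$ and $\int_0^\ep|a|\lesssim1$. Fix $\vartheta\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\cK$, and put
\begin{align*}
[\alpha]&=\|\alpha\|_{L^\infty H^1}+\|\alpha\|_{L^2H^2}+\|\partial_t\alpha\|_{L^1L^2}+\|(1-\vartheta)\partial_t\alpha\|_{L^2L^2},\\
|v|_*&=\|v\|_{L^\infty L^6}+\|A^{1/8}v\|_{L^\infty L^2}+\ep^{-1/16}\|\nabla v\|_{L^2L^3}.
\end{align*}
The first lemma treats the transport without the incompressibility constraint.

\begin{lemma}\label{heat}
Assume $[H1]$ and $[H2]$, and let $q$ be large depending on $\gamma$. Let $F\in L^2L^2$, and let $F'\in L^\infty H_0^1$ be supported in $\cK$. For large $K$, the solution of
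\[
\partial_t\alpha-\nu\Delta\alpha+a\cT\alpha=F+aF',\qquad\alpha|_{\partial\Omega}=0,\qquad\alpha(0)=0,
\]
satisfies $[\alpha]\le K^C(\|F\|_{L^2L^2}+\|F'\|_{L^\infty H^1})$.
\end{lemma}

\begin{proof}
Since $\cT:H^1\to L^2$ is bounded, there is a unique solution in $L^2H^2\cap H^1L^2$. Write $\Phi=\Phi_{b(t/\ep)}$ and $\beta=\Phi^*\alpha$. The Lie derivative drops out:
\[
\partial_t\beta=\nu\sum_{i,j}g^{ij}\partial_i\partial_j\beta+\mathcal L\beta+\Phi^*(F+aF'-aZP\alpha).
\]
Here $\mathcal L$ is a first-order operator with coefficients bounded by $K^C$. The matrix $g=(D\Phi^{\mathsf T}D\Phi)^{-1}$ satisfies $g\ge K^{-C}$ and $\|g\|_{C^1}\le K^C$, and it is the identity outside $\cK$. Split the following integral with $\vartheta$, and integrate by parts twice in the compactly supported piece:
\begin{align*}
\sum_{i,j}\int g^{ij}\partial_i\partial_j\beta\cdot\Delta\beta
&\ge\int(1-\vartheta)|\Delta\beta|^2+\sum_{i,j,k}\int\vartheta g^{ij}\partial_i\partial_k\beta\cdot\partial_j\partial_k\beta-K^C\|\nabla\beta\|\,\|\beta\|_{H^2}\\
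&\ge K^{-C}\|\Delta\beta\|^2-K^C\|\nabla\beta\|^2 .
\end{align*}
Test the equation with $-\Delta\beta$, and integrate by parts in the two terms that contain $a$. By [H2], $\|\Phi^*(ZP\alpha)\|_{H^1}\lesssim\|\nabla\beta\|$. We obtain, with $C'$ independent of $K$,
\[
\frac d{dt}\|\nabla\beta\|^2+K^{-C}\|\Delta\beta\|^2\le(K^C+C'|a|)\|\nabla\beta\|^2+K^C\big(\|F\|^2+|a|\,\|F'\|_{H^1}^2\big).
\]
If $\ep K^C\le1$, Gronwall's lemma gives the required bound for $\beta$ in $L^\infty H^1\cap L^2H^2$. By [H1], the same bound holds for $\alpha$. The equation for $\alpha$ then bounds the two norms of $\partial_t\alpha$, because $\int|a|\lesssim1$ and the terms containing $a$ are supported in $\cK$.
\end{proof}

The second lemma restores incompressibility and the no-slip condition. This creates a weak boundary layer, whose vorticity has no time to reach $\cK$.

\begin{lemma}\label{stokes}
Let $\alpha\in L^2(H^2\cap H_0^1)\cap H^1L^2$ with $\alpha(0)\in V$. Let $v$ be the strong solution of
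\[
\partial_tv+\nu Av=P(\partial_t\alpha-\nu\Delta\alpha),\qquad v(0)=\alpha(0).
\]
Then
\begin{gather}
|v|_*\lesssim[\alpha],\label{a}\\
\|\curl(v-\alpha)\|_{L^\infty L^2(\supp\vartheta)}\lesssim\ep^2[\alpha],\label{b}\\
\|v-P\alpha\|_{L^\infty L^2}+\|\vartheta(v-P\alpha)\|_{L^\infty H^1}\lesssim\ep^{1/10}[\alpha].\label{c}
\end{gather}
\end{lemma}

\begin{proof}
Let $g\in L^2$ be supported in $\supp\vartheta$. Near $\partial\Omega$, the field $Pg$ is the gradient of a harmonic function with zero Neumann data. Its trace is therefore tangent, with $H^{3/2}$ norm $\lesssim\|g\|$. Let $Rg$ solve the homogeneous stationary Stokes system with this trace. Then
\[
Rg\in H,\qquad\|Rg\|_{H^2}\lesssim\|g\|,\qquad P\Delta Rg=0 .
\]
On such fields $g$, the operator $Q=P-R$ is bounded from $H^1$ to $V$ and from $H^2$ to $D(A)$, and $AQg=-P\Delta g$. Consequently
\[
(\partial_t+\nu A)\big(v-Q(\vartheta\alpha)\big)=P(\partial_t-\nu\Delta)\big((1-\vartheta)\alpha\big)+R(\vartheta\partial_t\alpha).
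\]
The $H^1$ energy estimate for the Stokes system now gives
\[
v=v_1+\int_0^te^{-\nu(t-s)A}R(\vartheta\partial_s\alpha)\,ds,\qquad\|v_1\|_{L^\infty V}+\|v_1\|_{L^2D(A)}\lesssim[\alpha].
\]
Interpolation yields $\|\nabla v_1\|_{L^2L^3}\le\ep^{1/4}\|\nabla v_1\|_{L^4L^3}\lesssim\ep^{1/4}[\alpha]$, so $|v_1|_*\lesssim[\alpha]$. For $w\in H\cap H^1$, [S1] gives
\[
\|\nabla e^{-\nu tA}w\|\lesssim t^{-3/8}\|w\|_{H^1},\qquad\|\nabla e^{-\nu tA}w\|_6\lesssim t^{-1/2}\|w\|_{H^1}.
\]
Hence $\|\nabla e^{-\nu tA}w\|_3\lesssim t^{-7/16}\|w\|_{H^1}$, and $|e^{-\nu tA}w|_*\lesssim\|w\|_{H^1}$. Since $\|R(\vartheta\partial_t\alpha)\|_{L^1H^1}\lesssim[\alpha]$, Minkowski's inequality proves \eqref{a}.

The field $\varpi=\curl(v-\alpha)$ solves $\partial_t\varpi=\nu\Delta\varpi$ in $\Omega$ and vanishes at $t=0$. By \eqref{a}, $\|\varpi\|_{L^2L^2}\lesssim[\alpha]$. For any interior cutoff $\vartheta_1$,
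\[
\|\vartheta_1\varpi(t)\|^2\le2\nu\int_0^t\big\||\nabla\vartheta_1|\varpi\big\|^2ds .
\]
Use this with five nested cutoffs. Each application after the first gains a factor $\ep^{1/2}$, which proves \eqref{b}.

Finally, $w=v-P\alpha$ satisfies $w(0)=0$ and $\partial_tw=-\nu Av-\nu P\Delta\alpha$. Thus $\|A^{-1/2}w(t)\|\lesssim\ep^{1/2}[\alpha]$, and
\[
\|w\|\le\|A^{-1/2}w\|^{1/5}\|A^{1/8}w\|^{4/5}\lesssim\ep^{1/10}[\alpha].
\]
Since $\dv w=0$ and $\curl w=\varpi$, the div--curl estimate for $\vartheta w$ and \eqref{b} complete the proof of \eqref{c}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The field
\[
\alpha^0(t)=U(b(t/\ep))\Big(u_0+\int_0^{t/\ep}U(-b(s))f(s)\,ds\Big)
\]
solves $\partial_t\alpha^0+a\cT\alpha^0=\ep^{-1}f(t/\ep)$ and equals $u_0$ outside $\cK$. By [H1] and [H2], $\|\alpha^0\|_{L^\infty H^2}+[\alpha^0]\le K^C$.

Let $\mathcal B$ be the closed unit ball of pairs $(G,G')\in L^2L^2\times L^\infty H_0^1$ with $G'$ supported in $\cK$. Given such a pair, let $\alpha^1$ be the solution in Lemma \ref{heat} with $F=G+\nu\Delta\alpha^0$ and $F'=G'$. Then
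\begin{equation}\label{a1}
[\alpha^1]\le K^C\big(\ep^{1/2}+\|(G,G')\|\big).
\end{equation}
Put $\alpha=\alpha^0+\alpha^1$, and let $v$ be given by Lemma \ref{stokes}. Since $P$ annihilates gradients,
\[
\partial_tv+\nu Av=P\big(\ep^{-1}f(t/\ep)+G+aG'-a(\curl\alpha)X-aZP\alpha\big).
\]
Thus $v$ solves \eqref{fast} if $(G,G')$ is a fixed point of
\[
\Psi(G,G')=\Big(r(v)-v\cdot\nabla v-a\big(\curl(v-\alpha)\big)X,\ \ -Z(v-P\alpha)\Big).
\]
The affine map $(G,G')\mapsto\alpha$ has size and Lipschitz constant at most $K^C$ on $\mathcal B$, in the norm $[\,\cdot\,]$. The map $\alpha\mapsto v$ is linear, and H\"older's inequality gives
\[
\|v\cdot\nabla\tilde v\|_{L^2L^2}\le\ep^{1/16}|v|_*|\tilde v|_* .
\]
By \eqref{a}--\eqref{c} and the hypothesis on $r$, the map $\Psi$ has size and Lipschitz constant at most $K^C\ep^{1/16}$ on $\mathcal B$. For $q$ large depending on $\gamma$, it is a contraction of $\mathcal B$, and its fixed point has norm at most $K^C\ep^{1/16}$.

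At the fixed point, \eqref{a1} gives $\|\alpha(\ep)-\alpha^0(\ep)\|_{H^1}\le K^C\ep^{1/16}$. The inequality $\|w\|_4\le\|w\|^{1/4}\|w\|_6^{3/4}$, with \eqref{a} and \eqref{c}, gives $\|v(\ep)-P\alpha(\ep)\|_4\le K^C\ep^{1/40}$. Both bounds tend to zero if $q$ is large enough. Since $b(1)=0$, we have $P\alpha^0(\ep)=u_0+P\int_0^1U(-b(s))f(s)\,ds$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $n$ be large, and take $\xi$ from [H3]. Write $\mathcal O\theta=(\langle\varphi(\cdot),w_{ij}\rangle)_{i<j}$ for the observation of \eqref{adj}. The definition of $\chi_n$ and the bound $\|\varphi(0)\|\le C\|\theta\|$ give
\[
\|\varphi(0)\|\le e^{Cn^{16}}\|\mathcal O\theta\|_{L^2(0,2\tau)}+e^{-n^{16}}\|\theta\|\qquad(\theta\in H).
\]
Let $v_0\in V$ with $\|v_0\|_{H^1}\le\delta_n:=\exp(-n^{33/2})$. Extend the functional $(\mathcal O\theta,\theta)\mapsto\langle v_0,\varphi(0)\rangle$ by the Hahn--Banach theorem. We get $\lambda=(\lambda_{ij})\in L^2(0,2\tau)$ and $w\in H$ such that
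\[
\langle v_0,\varphi(0)\rangle+\int_0^{2\tau}\lambda\cdot\mathcal O\theta\,dt=\langle w,\theta\rangle,\qquad
\|\lambda\|_{L^2}\le e^{Cn^{16}}\delta_n,\qquad\|w\|\le e^{-n^{16}}\delta_n .
\]
Extend $\lambda$ by zero to $(0,3\tau)$, and let
\[
\partial_t\tilde v+\nu A\tilde v+P(\bar u\cdot\nabla\tilde v+\tilde v\cdot\nabla\bar u)=\sum_{i<j}\lambda_{ij}w_{ij},\qquad\tilde v(0)=v_0 .
\]
By duality, $\tilde v(2\tau)=w$. Hence $\|\tilde v(3\tau)\|_{H^1}\le Cne^{-n^{16}}\delta_n$.

In $\cX=C([0,3\tau];V)\cap L^2(0,3\tau;D(A))$, the $H^1$ energy estimate for this linear equation is uniform in $n$. It gives $\|\tilde v\|_\cX\le e^{Cn^{16}}\delta_n$, which tends to zero. Also $\|v\cdot\nabla v'\|_{L^2L^2}\le C\|v\|_\cX\|v'\|_\cX$. By contraction, the equation with $P(v\cdot\nabla v)$ added on the left has a solution $v$ with $\|v-\tilde v\|_\cX\le e^{Cn^{16}}\delta_n^2$.

By \eqref{loop}, $u=\bar u+v$ solves \eqref{NS} with $u(0)=v_0$ and the $E$-valued force $\bar\eta+\sum\lambda_{ij}w_{ij}$. For large $n$,
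\[
\|u(3\tau)\|_{H^1}\le Cne^{-n^{16}}\delta_n+e^{Cn^{16}}\delta_n^2\le\delta_{n+1},
\]
because $\log(\delta_n/\delta_{n+1})=O(n^{31/2})$. Both $\|u\|_\cX$ and the $L^2$ norm of the force are $O(1/n)$.

Choose $n_0$ large with $T_*=\sum_{n\ge n_0}3n^{-2}\le T$, and put $\delta=\delta_{n_0}$. Concatenating the steps $n\ge n_0$ gives a control in $L^2(0,T_*;E)$ and a solution in $L^2(0,T_*;D(A))$ that tends to $0$ in $V$ as $t\uparrow T_*$. Extend both by zero.
\end{proof}

\section{Some remarks on other forms of the problem}\label{S7}

\begin{remark}
Let $u_0\in H$. A Leray--Hopf solution with $\eta=0$ belongs to $V$ at some time $t_0<T$. Continuing it from $t_0$ by Theorem \ref{T1} or \ref{T2} gives a controlled weak solution that satisfies the energy inequality and has the stated terminal property. For $d=2$, it is the unique weak solution for that control.
\end{remark}

\begin{remark}
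Lions' problem is also posed with the velocity left free on a nonempty open part of $\partial\Omega$. Enlarge $\Omega$ smoothly across that part, extend $u_0\in V$ by zero, and place $D$ in the added region. The restriction to $\Omega$ of the solution in Theorem \ref{T1} solves the unforced equations, obeys the no-slip condition on the rest of $\partial\Omega$, and vanishes at time $T$.
\end{remark}

\begin{remark}
Let $\hat u$ be an unforced solution on $[T/2,T]$ that is bounded and has $\partial_t\hat u\in L^2((T/2,T)\times\Omega)$. Fern\'andez-Cara et al.\ (2004) proved that every state of $H_4$ sufficiently close to $\hat u(T/2)$ can be driven exactly to $\hat u(T)$ by a force in $L^2((T/2,T)\times D)$. With Theorem \ref{T2}, this gives global exact controllability to such trajectories by forces supported in $D$. We do not claim that these forces can be taken in $E$.
\end{remark}

\begin{remark}
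Theorem \ref{T2} answers the no-slip analogue of the question of Agrachev (2014), with actuators that are localized forces and are not all solenoidal. The proof involves nested limits and gives no useful bound on the size of the control for large data.
\end{remark}

\section*{References}
\begin{description}\small
\item Agrachev, A.~A. (2014). Some open problems. In {\it Geometric Control Theory and Sub-Riemannian Geometry}, Springer INdAM Ser. {\bf 5}, 1--13.
\item Agrachev, A.~A. and Sarychev, A.~V. (2005). Navier--Stokes equations: controllability by means of low modes forcing. {\it J. Math. Fluid Mech.} {\bf 7}, 108--152.
\item Avdonin, S.~A. and Ivanov, S.~A. (1995). {\it Families of Exponentials}. Cambridge University Press.
\item Castro, C. and Zuazua, E. (2005). Unique continuation and control for the heat equation from an oscillating lower dimensional manifold. {\it SIAM J. Control Optim.} {\bf 43}, 1400--1434.
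\item Chaves-Silva, F.~W. and Lebeau, G. (2016). Spectral inequality and optimal cost of controllability for the Stokes system. {\it ESAIM Control Optim. Calc. Var.} {\bf 22}, 1137--1162.
\item Coron, J.-M. (1996). On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions. {\it ESAIM Control Optim. Calc. Var.} {\bf 1}, 35--75.
\item Coron, J.-M. and Fursikov, A.~V. (1996). Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary. {\it Russian J. Math. Phys.} {\bf 4}, 429--448.
\item Coron, J.-M. and Lissy, P. (2014). Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components. {\it Invent. Math.} {\bf 198}, 833--880.
\item Coron, J.-M., Marbach, F. and Sueur, F. (2020). Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions. {\it J. Eur. Math. Soc.} {\bf 22}, 1625--1673.
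\item Coron, J.-M., Marbach, F., Sueur, F. and Zhang, P. (2019). Controllability of the Navier--Stokes equation in a rectangle with a little help of a distributed phantom force. {\it Ann. PDE} {\bf 5}, no.~17.
\item Dos Santos Ferreira, D., Kenig, C.~E., Sj\"ostrand, J. and Uhlmann, G. (2009). On the linearized local Calder\'on problem. {\it Math. Res. Lett.} {\bf 16}, 955--970.
\item Fern\'andez-Cara, E., Guerrero, S., Imanuvilov, O.~Yu. and Puel, J.-P. (2004). Local exact controllability of the Navier--Stokes system. {\it J. Math. Pures Appl.} {\bf 83}, 1501--1542.
\item Fujita, H. and Morimoto, H. (1970). On fractional powers of the Stokes operator. {\it Proc. Japan Acad.} {\bf 46}, 1141--1143.
\item Fursikov, A.~V. and Imanuvilov, O.~Yu. (1999). Exact controllability of the Navier--Stokes and Boussinesq equations. {\it Russian Math. Surveys} {\bf 54}, 565--618.
\item Galdi, G.~P. (2011). {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition. Springer.
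\item Giga, Y. (1985). Domains of fractional powers of the Stokes operator in $L_r$ spaces. {\it Arch. Rational Mech. Anal.} {\bf 89}, 251--265.
\item Giga, Y. and Miyakawa, T. (1985). Solutions in $L_r$ of the Navier--Stokes initial value problem. {\it Arch. Rational Mech. Anal.} {\bf 89}, 267--281.
\item Glass, O. and Horsin, T. (2010). Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches. {\it J. Math. Pures Appl.} {\bf 93}, 61--90.
\item Glatt-Holtz, N.~E., Herzog, D.~P. and Mattingly, J.~C. (2018). Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. {\it Ann. PDE} {\bf 4}, no.~16.
\item Guerrero, S., Imanuvilov, O.~Yu. and Puel, J.-P. (2012). A result concerning the global approximate controllability of the Navier--Stokes system in dimension 3. {\it J. Math. Pures Appl.} {\bf 98}, 689--709.
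\item Imanuvilov, O.~Yu. (2001). Remarks on exact controllability for the Navier--Stokes equations. {\it ESAIM Control Optim. Calc. Var.} {\bf 6}, 39--72.
\item Lebeau, G. and Robbiano, L. (1995). Contr\^ole exact de l'\'equation de la chaleur. {\it Comm. Partial Differential Equations} {\bf 20}, 335--356.
\item Lions, J.-L. (1991). Exact controllability for distributed systems. Some trends and some problems. In {\it Applied and Industrial Mathematics (Venice, 1989)}, Kluwer, 59--84.
\item Liu, Z. and Xiang, S. (2026). Asymptotic strong Feller and weak observability inequality. arXiv:2607.17177.
\item Nersesyan, V. (2021). A proof of approximate controllability of the 3D Navier--Stokes system via a linear test. {\it SIAM J. Control Optim.} {\bf 59}, 2411--2427.
\item Nersesyan, V. and Rissel, M. (2025). Localized and degenerate controls for the incompressible Navier--Stokes system. {\it Comm. Pure Appl. Math.} {\bf 78}.
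\item Shirikyan, A. (2006). Approximate controllability of three-dimensional Navier--Stokes equations. {\it Comm. Math. Phys.} {\bf 266}, 123--151.
\item Uchida, M. and Yoshida, N. (2012). Nondegeneracy of random field and estimation of diffusion. arXiv preprint, December 2012.
\end{description}
\end{document}
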